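\documentclass[11pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sdepth}{sdepth}
\DeclareMathOperator{\spdim}{spdim}
\DeclareMathOperator{\fdepth}{fdepth}
\newcommand{\NEXP}{\mathrm{NEXP}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}

\begin{document}

\title{How hard it is to compute the Stanley depth of a monomial ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Herzog, Vladoiu and Zheng reduced the computation of the Stanley depth of a quotient of monomial ideals to a finite search. We determine the complexity of this problem. It is $\NEXP$-complete, already for squarefree monomial ideals $I$, and also for their residue class rings $S/I$. In particular, it admits no polynomial time algorithm. We further show that each of the differences $\depth I-\sdepth I$, $\depth S/I-\sdepth S/I$ and $\sdepth S/I-\sdepth I$ can be arbitrarily large. This disproves Stanley's conjecture for ideals, as well as conjectures of Katth\"an and of Herzog.
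\end{abstract}

\maketitle

\section*{Introduction}

Let $S=K[x_1,\ldots,x_n]$ be a polynomial ring over a field $K$, and let $J\subsetneq I\subset S$ be monomial ideals. A \emph{Stanley decomposition} writes the multigraded vector space $I/J$ as a finite direct sum of free $K[Z_i]$-modules $u_iK[Z_i]$, where $u_i$ is a monomial and $Z_i$ is a set of variables. The largest value of $\min_i|Z_i|$ over all such decompositions is the \emph{Stanley depth} $\sdepth I/J$.

Choose $g\in\mathbb N^n$ which bounds the exponent vectors of the generators of $I$ and $J$, and let $P^g_{I/J}$ be the poset of all $a\leq g$ with $x^a\in I\setminus J$. The main theorem of Herzog, Vladoiu and Zheng \cite[Corollary 2.5]{HVZ} states that
\begin{equation}\label{hvz}
\sdepth I/J=\max\ \min_i\ |\{j: d_i(j)=g(j)\}|,
\end{equation}
the maximum being taken over all partitions of $P^g_{I/J}$ into intervals $[c_i,d_i]$. Thus the Stanley depth is computable. The method was turned into an explicit algorithm in \cite{IZ} and extended to multigraded modules in \cite{IKM}. However, the poset can be exponentially large in terms of the generators, and the number of its partitions doubly exponential. It is natural to ask how much of this search can be avoided.

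The strongest answer known to us is due to Woodroofe \cite{Wo}. He proved that partitionability of $2$-dimensional simplicial complexes is NP-complete. Hence deciding whether $\sdepth S/I\geq k$ is NP-hard, and it is NP-complete for Stanley--Reisner rings of a fixed dimension at least $3$. For rings of unbounded dimension this leaves an exponential gap between the lower and the upper bound.

Our main result, Theorem~\ref{main}, closes the gap. Deciding whether $\sdepth I/J\geq k$ is complete for $\NEXP$, the class of problems solvable in nondeterministic exponential time. This remains true for squarefree ideals $I$ themselves, and for rings $S/I$ with $I$ squarefree and generated in degree at most $4$. So guessing a partition of the characteristic poset is optimal in the sense of complexity classes. Unlike NP-hardness, this gives lower bounds that depend on no conjecture: the problem has neither a polynomial time algorithm nor certificates of polynomial size, see Corollary~\ref{lower}.

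One may still hope to estimate the Stanley depth by other invariants. Stanley \cite{St} conjectured that it is bounded below by the depth. Duval, Goeckner, Klivans and Martin \cite{DGKM} found a ring with $\sdepth S/I=\depth S/I-1$, but the following three inequalities have, to our knowledge, remained open:
\[
\sdepth S/I\geq\depth S/I-1,\qquad \sdepth I\geq\depth I,\qquad \sdepth I\geq \sdepth S/I.
\]
The first was conjectured by Katth\"an \cite{Ka}, the second is Stanley's conjecture for ideals, and the third was conjectured by Herzog \cite[Conjecture 64]{He}; see also \cite{KY}. In the last section we show that each of them fails by an arbitrarily large amount (Corollaries~\ref{ringgap} and~\ref{idealgap}). The main tool is Theorem~\ref{transfer}, which transfers the behaviour of a squarefree quotient $I/J$ to an ideal. That section depends only on Section~1.

\section{Partitions of families of sets}

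In this section we fix notation and collect some elementary bounds. An input to an algorithm always lists the exponent vectors of the generators, written in binary.

\begin{Proposition}\label{upper}
Deciding whether $\sdepth I/J\geq k$ is a problem in $\NEXP$.
\end{Proposition}

\begin{proof}
For each variable, replace the distinct positive exponents with which it occurs in the minimal generators of $I$ and $J$ by $1,2,3,\ldots$, preserving their order. By \cite{Po} this does not change the Stanley depth. If there are $m$ generators, we may now take $g=(m,\ldots,m)$, so that $P^g_{I/J}$ has at most $(m+1)^n$ elements. We guess a partition, check it, and apply (\ref{hvz}).
\end{proof}

From now on all ideals are squarefree, and a set of variables is identified with its product. Let $P$ be a family of subsets of a finite ground set $X$. A \emph{partition} of $P$ is a partition into intervals $[A,B]=\{F: A\subset F\subset B\}$. We call $A$ the \emph{bottom} and $B$ the \emph{top} of the interval, and we say that $B$ \emph{omits} the elements of $X\setminus B$. We shall often use that an interval is closed under unions and intersections.

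Let $\spdim P$ be the least $r\geq0$ such that $P$ has a partition whose tops omit at most $r$ elements each, and put $\sdepth P=|X|-\spdim P$. Let $P_{I/J}$ be the family of squarefree monomials in $I\setminus J$. Then (\ref{hvz}), with $g=(1,\ldots,1)$, says that $\sdepth I/J=\sdepth P_{I/J}$.

For families $P$ and $Q$ on disjoint ground sets we put $P*Q=\{F\cup G: F\in P,\ G\in Q\}$. Multiplying partitions shows that
\[
\spdim P*Q\leq\spdim P+\spdim Q.
\]
If $P$ is a family on a disjoint union $X\cup Y$ and $G\subset Y$, then the \emph{slice} of $P$ at $G$ is $\{F\subset X: F\cup G\in P\}$. A partition of $P$ induces a partition of the slice: each interval $[A,B]$ with $A\cap Y\subset G\subset B$ contributes $[A\cap X,B\cap X]$.

Part (a) of the next lemma is the theorem of Bir\'o, Howard, Keller, Trotter and Young \cite{BHKTY} on the maximal ideal. Part (b) is the usual count behind its easy half.

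\begin{Lemma}\label{basic}
\begin{enumerate}
\item[(a)] The family of nonempty subsets of a set $W\neq\emptyset$ has Stanley depth $\lceil |W|/2\rceil$.
\item[(b)] Fix a partition of $P$. Let $F\notin P$, and let $W$ be a set of $2\rho+1$ elements with $F\cup\{w\}\in P$ for all $w\in W$. Let $B_w$ be the top of the interval containing $F\cup\{w\}$. If each $B_w$ omits at most $\rho$ elements of $W$, then each omits exactly $\rho$ of them.
\item[(c)] If every member of $P$ omits at most $n$ elements of $X$, then $\spdim(2^X\setminus P)\leq n+1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(b) For $w\neq w'$ the sets $F\cup\{w\}$ and $F\cup\{w'\}$ lie in different intervals, because $F\notin P$. These intervals cannot both contain $F\cup\{w,w'\}$, so $w'\notin B_w$ or $w\notin B_{w'}$. Hence $\sum_w|W\setminus B_w|\geq\binom{2\rho+1}{2}=\rho|W|$.

(c) The sets omitting at least $n+1$ elements form a skeleton of a simplex. It is shellable, so it has a partition whose tops omit exactly $n+1$ elements. We take the other members of $2^X\setminus P$ as singletons.
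\end{proof}

\section{Boolean formulas and partitions}

In this section we encode an $\NEXP$-hard problem in a simplicial complex which has exponentially many faces but a short description.

A \emph{cube system} consists of an integer $t\geq1$ and a list of clauses (disjunctions of literals), divided into classes $\Phi_0,\ldots,\Phi_t$. Two points of $\{0,1\}^t$ are \emph{$i$-neighbours} if they differ exactly in the $i$th coordinate. A \emph{solution} is a family of truth assignments $\alpha_a$, $a\in\{0,1\}^t$, such that
\begin{enumerate}
\item[(i)] each $\alpha_a$ satisfies all clauses of $\Phi_0$;
\item[(ii)] if $a$ and $b$ are $i$-neighbours, then each clause of $\Phi_i$ is satisfied by $\alpha_a$ or by $\alpha_b$.
\end{enumerate}
The system is \emph{normal} if every variable occurs exactly three times, in three different clauses, twice positively and once negatively.

\begin{Lemma}\label{cube}
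It is $\NEXP$-hard to decide whether a normal cube system has a solution.
\end{Lemma}

\begin{proof}
We start from dependency quantified Boolean formulas. Here one is given a Boolean formula $\psi(\xi_1,\ldots,\xi_t,\eta_1,\ldots,\eta_m)$ and sets $D_1,\ldots,D_m\subset[t]$. One asks for functions $f_j\colon\{0,1\}^t\to\{0,1\}$, with $f_j$ depending only on the coordinates in $D_j$, such that $\psi(a,f_1(a),\ldots,f_m(a))$ holds for all $a$. Deciding whether they exist is $\NEXP$-complete \cite{PRA}.

A cube system can express three kinds of conditions. First, any Boolean formula can be imposed on all $\alpha_a$ by clauses in $\Phi_0$, using one auxiliary variable for each subformula. Second, placing the clauses $y$ and $\neg y$ in $\Phi_i$ says that $y$ \emph{flips in direction $i$}, that is, it takes different values at any two $i$-neighbours. Third, let $\pi$ be a new variable which is required to flip in all directions. Then $y$ is constant in direction $i$ if and only if a new variable $y'$, subject to $y'=y+\pi\bmod 2$, flips in direction $i$.

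Now impose $\psi$. Require $\xi_i$ to flip in direction $i$ and to be constant in all other directions, and require $\eta_j$ to be constant in the directions outside $D_j$. Functions $f_j$ as above give a solution with $\xi_i=a_i$, $\eta_j=f_j(a)$ and $\pi=\sum a_i \bmod 2$. Conversely, for any solution there is a $c\in\{0,1\}^t$ with $\alpha_a(\xi_i)=a_i+c_i \bmod 2$, and the functions $f_j(a)=\alpha_{a+c}(\eta_j)$ are as required.

It remains to normalize, which is done in the standard way. We may assume that no clause contains a variable twice. List every clause twice, so that each variable $y$ has $s\geq2$ occurrences. Replace them by new variables $y_1,\ldots,y_s$, and add the clauses $\neg y_j\vee y_{j+1}$ to $\Phi_0$, with indices modulo $s$. Finally replace $y_j$ by its negation if it has two negative occurrences.
\end{proof}

Fix a normal cube system. We first build a $2$-dimensional complex $\Lambda$. Its vertex set $V$ consists of
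\begin{itemize}
\item vertices $p_y,q_y,q'_y$ for each variable $y$;
\item vertices $u_c,u'_c$ for each clause $c$, and a further vertex $z_c$ if $c\notin\Phi_0$;
\item three vertices $s_0,s_1,s_2$.
\end{itemize}
The vertices $p_y$ are called \emph{special}. We put
\[
f_y=\{p_y,q_y,q'_y\},\qquad e_c=\{u_c,u'_c\},\qquad \gamma_c=e_c\cup\{z_c\}\quad(c\notin\Phi_0).
\]
Assign the sides $\{p_y,q_y\}$ and $\{p_y,q'_y\}$ of $f_y$ to the two positive occurrences of $y$, and the side $\{q_y,q'_y\}$ to the negative one. For an occurrence $o$ of $y$ in $c$, let $e_o$ be its side, choose $v_o\in e_o\setminus\{p_y\}$, and put
\[
e'_o=\{v_o,u_c\},\qquad g_o=e_o\cup\{u_c\},\qquad h_o=e_c\cup\{v_o\}.
\]
The edges $e_o$, $e'_o$ and $e_c$ are called \emph{critical}. An edge is \emph{spare} if it contains a special vertex, contains no $s_j$, and is not critical.

The complex $\Lambda$ consists of all subsets of $V$ with at most two elements, the triangles $f_y,g_o,h_o,\gamma_c$, the triangles $\{p_y,s_i,s_j\}$ with $i\neq j$, and the triangles $e\cup\{s_0\}$ with $e$ spare. Since a variable occurs at most once in a clause, the triangles on the critical edges are exactly the following:
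\begin{equation}\label{incidence}
\begin{gathered}
e_o\subset f_y,\ g_o;\qquad e'_o\subset g_o,\ h_o;\\
e_c\subset h_o\ \text{ (for $o$ in $c$)},\quad e_c\subset\gamma_c\ \text{ (if $c\notin\Phi_0$)}.
\end{gathered}
\end{equation}
Let $L$ be the family of faces of $\Lambda$ which contain a special vertex or a critical edge. Every triangle of $\Lambda$ belongs to $L$.

Next we add \emph{address vertices} $x_i^0,x_i^1$ for $i\in[t]$, and let $X$ be the union of $V$ and the set of address vertices. Let $\Omega$ be the complex of all sets of address vertices containing no pair $\{x_i^0,x_i^1\}$. Put
\[
\Delta=\Omega*\Lambda,\qquad k=t+3.
\]
Every face of $\Delta$ has at most $k$ elements. For $a\in\{0,1\}^t$ write $\sigma_a=\{x_1^{a_1},\ldots,x_t^{a_t}\}$ and $\sigma_a^i=\sigma_a\setminus\{x_i^{a_i}\}$. We define two disjoint families of faces:
\begin{align*}
C&=\{\sigma_a\cup F: F\in L\}\ \cup\ \{\sigma_a^i\cup\gamma_c: i\geq1,\ c\in\Phi_i\},\\
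E&=\{\sigma_a\cup\{v\}: v\in V \text{ not special}\}\ \cup\ \{\sigma_a^i\cup e_c: i\geq1,\ c\in\Phi_i\},
\end{align*}
where $a$ runs through $\{0,1\}^t$. The family $C$ is closed upwards in $\Delta$, and each member of $E$ has $k-2$ elements.

\begin{Proposition}\label{encode}
\begin{enumerate}
\item[(a)] If the cube system has a solution, then $C$ has a partition all of whose tops have $k$ elements.
\item[(b)] Suppose that $C$ is covered by pairwise disjoint intervals of $\Delta$ whose tops have $k$ elements and which contain no member of $E$. Then the cube system has a solution.
\end{enumerate}
\end{Proposition}

\begin{proof}
(a) To an assignment $\alpha$ satisfying $\Phi_0$ we associate the following intervals. An occurrence is called true or false according to the value of its literal.
\begin{itemize}
\item For $y$ true: $[\{p_y\},f_y]$ and $[\{p_y,s_j\},\{p_y,s_j,s_{j+1}\}]$ for $j\in\mathbb Z/3$.
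\item For $y$ false: $[\{q_y,q'_y\},f_y]$, $[\{p_y\},\{p_y,s_0,s_1\}]$ and $[\{p_y,s_2\},\{p_y,s_2,s_0\}]$.
\item For a spare edge $e$: $[e,e\cup\{s_0\}]$.
\item For a true occurrence $o$: $[e'_o,g_o]$. For a false one: $[e_o,g_o]$ and $[e'_o,h_o]$.
\item For a satisfied clause $c$: $[e_c,h_o]$, for one true occurrence $o$ in $c$. For any other clause: $[e_c,\gamma_c]$.
\end{itemize}
The interval with top $f_y$ contains $e_o$ exactly when $o$ is a true occurrence of $y$. Hence these intervals, together with the remaining triangles as singletons, partition $L$. If $\alpha$ satisfies a clause $c\notin\Phi_0$, then $\gamma_c$ is one of the singletons.

Do this for each $\alpha_a$ and adjoin $\sigma_a$ to all sets. It remains to cover the sets $\sigma_a^i\cup\gamma_c=\sigma_b^i\cup\gamma_c$, where $a,b$ are $i$-neighbours and $c\in\Phi_i$. One of $\alpha_a,\alpha_b$, say $\alpha_a$, satisfies $c$. We replace the singleton $\sigma_a\cup\gamma_c$ by $[\sigma_a^i\cup\gamma_c,\sigma_a\cup\gamma_c]$. No singleton is used twice, since $c$ determines $i$.

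(b) Fix $a$. We say that a triangle $T$ \emph{takes} an edge $e\subset T$ if $\sigma_a\cup e$ lies in a given interval with top $\sigma_a\cup T$. Every critical edge is taken by some triangle. If $T$ takes two edges, then their common vertex $v$ is special, because the interval also contains $\sigma_a\cup\{v\}$.

Let $\alpha_a(y)$ be true if and only if $f_y$ takes a side containing $p_y$. In that case $f_y$ does not take $\{q_y,q'_y\}$. So in either case $f_y$ does not take $e_o$ if $o$ is a false occurrence of $y$, say in $c$. By (\ref{incidence}), $g_o$ then takes $e_o$, and therefore does not take $e'_o$. Hence $h_o$ takes $e'_o$, and therefore does not take $e_c$.

Suppose that $\alpha_a$ does not satisfy $c$. By what we just showed, $e_c$ is taken by $\gamma_c$, so $c\in\Phi_i$ for some $i\geq1$. The interval with top $\sigma_a\cup\gamma_c$ does not contain $\sigma_a^i\cup\gamma_c$, for otherwise it would contain $\sigma_a^i\cup e_c\in E$. The set $\sigma_a^i\cup\gamma_c$ belongs to $C$, and its only other possible top is $\sigma_b\cup\gamma_c$, where $b$ is the $i$-neighbour of $a$. The same argument, applied to $b$, shows that $\alpha_b$ satisfies $c$.
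\end{proof}

\section{The complexity of the Stanley depth}

We now come to the main result. Completeness refers to polynomial time many-one reductions.

\begin{Theorem}\label{main}
Given monomial ideals $J\subsetneq I$ and an integer $\ell$, it is $\NEXP$-complete to decide whether $\sdepth I/J\geq\ell$. The problem remains $\NEXP$-complete for each of the following classes of modules:
\begin{enumerate}
\item[(a)] rings $S/I$, where $I$ is squarefree and generated in degree at most $4$;
\item[(b)] squarefree monomial ideals $I$.
\end{enumerate}
\end{Theorem}

By Proposition~\ref{upper} and Lemma~\ref{cube}, it suffices to reduce normal cube systems to (a) and to (b). We keep the notation of Section~2. The difficulty is that $C$ has exponentially many minimal elements, while only polynomially many generators may be written down.

We first enlarge $\Delta$. Say that $\sigma_a\cup\{v\}\in E$ has \emph{type} $v$, and that $\sigma_a^i\cup e_c\in E$ has type $c$. For each type $\tau$ we add two vertices $d_\tau,d'_\tau$ to $X$, and call the resulting set $X^+$. Let $\Delta^+$ be the complex generated by $\Delta$ and the sets $G\cup\{d_\tau,d'_\tau\}$, where $G\in E$ has type $\tau$. Let $C^+$ consist of $C$ and of all sets
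\[
G\cup\{d_\tau\},\qquad G\cup\{d'_\tau\},\qquad G\cup\{d_\tau,d'_\tau\}
\]
with $G\in E$ of type $\tau$. Attaching a simplex in order to use up a face is a device which also appears in \cite{Wo}.

Every face of $\Delta^+$ has at most $k$ elements. No member of $E$ contains a member of $C$, so $C^+$ is closed upwards in $\Delta^+$. Every nonface of $\Delta^+$ contains one of the following nonfaces:
\begin{itemize}
\item a pair $\{x_i^0,x_i^1\}$;
\item a nonface of $\Lambda$ with three or four elements;
\item a pair $\{d,v\}$, where $d\in\{d_\tau,d'_\tau\}$, and $v\notin\{d_\tau,d'_\tau\}$ lies in no member of $E$ of type $\tau$.
\end{itemize}

\begin{Lemma}\label{sets}
One can compute in polynomial time sets $U_1,\ldots,U_\nu\subset X^+$ such that a face of $\Delta^+$ belongs to $C^+$ if and only if it is contained in no $U_j$.
\end{Lemma}

\begin{proof}
Let $M\subset[t]$ have at most two elements, and let $F\subset X^+$ consist of at most four vertices which are not address vertices. Put $U(M,F)=F\cup\{x_i^0,x_i^1: i\notin M\}$. We let $U_1,\ldots,U_\nu$ be those sets $U(M,F)$ which contain no member of $C^+$. The family $C^+$ is invariant under each exchange $x_i^0\leftrightarrow x_i^1$. So we only need to test the members whose address vertices lie in $\sigma_{(0,\ldots,0)}$, and there are polynomially many of these.

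Let $H\in\Delta^+\setminus C^+$. Let $F$ be the set of its non-address vertices, so that $|F|\leq4$, and let $M$ be the set of $i$ with $x_i^0,x_i^1\notin H$. If $|M|\geq2$, choose $M'\subset M$ with $|M'|=2$. Then $U(M',F)$ contains $H$ but no member of $C^+$, because such a member misses at most one index. If $|M|\leq1$, then $U(M,F)$ contains $H$. If it contained a member of $C^+$, then by invariance so would $H$. This is impossible, since $C^+$ is closed upwards.
\end{proof}

In both reductions, $W_1,\ldots,W_\nu$ are disjoint sets of $2k$ new variables each.

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Let $S$ be the polynomial ring on $X^+\cup W_1\cup\cdots\cup W_\nu$. Let $I$ be generated by the nonfaces of $\Delta^+$ listed above and by all products $vw$ with $w\in W_j$ and $v\in X^+\setminus U_j$. Then $P_{S/I}$ consists of the sets $H\cup Y$ with $H\in\Delta^+$ and $Y\subset W(H)$, where $W(H)$ is the union of those $W_j$ for which $H\subset U_j$. By Lemma~\ref{sets}, $W(H)=\emptyset$ if $H\in C^+$, and $|W(H)|\geq2k$ otherwise. We claim that $\sdepth S/I\geq k$ if and only if the cube system has a solution.

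Suppose there is a solution. Partition $C$ by Proposition~\ref{encode}(a). For $G\in E$ of type $\tau$ take the interval $[G,G\cup\{d_\tau,d'_\tau\}]$, and partition the sets $G\cup Y$ with $\emptyset\neq Y\subset W(G)$ by Lemma~\ref{basic}(a). For $H\in\Delta^+\setminus(C^+\cup E)$ take $[H,H\cup W(H)]$. This is a partition of $P_{S/I}$, and all its tops have at least $k$ elements.

Conversely, suppose such a partition is given. An interval which meets $C^+$ has its top in $C^+$, and this top has exactly $k$ elements. For $G\in E$ of type $\tau$, the only possible top for $G\cup\{d_\tau\}$ and for $G\cup\{d'_\tau\}$ is $G\cup\{d_\tau,d'_\tau\}$. So these two sets lie in one interval. That interval contains $G$ and does not meet $C$. Hence the intervals which meet $C$ satisfy the hypothesis of Proposition~\ref{encode}(b).
\end{proof}

In an ideal every superset of a generator is available as a top. For part (b) we therefore have to keep the nonfaces of $\Delta$ occupied. We begin by arranging them in layers.

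\begin{Lemma}\label{layers}
One can compute in polynomial time nonfaces $N_1,\ldots,N_m$ of $\Delta$ and integers $k_1\geq\cdots\geq k_m\geq k$ with the following properties. Every nonface contains some $N_l$. The family $\cN_l$ of subsets of $X$ which contain $N_l$, but no $N_j$ with $j<l$, has a partition all of whose tops have $k_l$ elements.
\end{Lemma}

\begin{proof}
Identify $V$ with $\{1,\ldots,|V|\}$. We list first the pairs $\{x_i^0,x_i^1\}$ for $i=1,\ldots,t$, then the $4$-subsets of $V$ in order of increasing largest element, and finally the $3$-subsets of $V$ which are not in $\Lambda$.

Let $\Omega_j$ be the restriction of $\Omega$ to the first $j$ pairs. It has a partition whose tops have $j$ elements, namely the product over $i\leq j$ of the partitions $[\emptyset,\{x_i^0\}]\cup[\{x_i^1\},\{x_i^1\}]$. The layer of the $i$th pair is the product of $\Omega_{i-1}$ with one interval, and its tops have $|X|-i+1$ elements. The first $4$-set contained in a subset of $V$ consists of the four smallest elements of that subset. So the layer of a $4$-set $N$ with largest element $v$ is $\Omega*[N,N\cup\{v+1,\ldots,|V|\}]$, and its tops have $t+4+|V|-v\leq|X|-t$ elements. The layer of a $3$-set $N$ is $\Omega*\{N\}$, with tops of $k$ elements.
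\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
Put $\cN_{m+1}=\Delta$ and $k_{m+1}=k$. Then $2^X$ is the disjoint union of $\cN_1,\ldots,\cN_{m+1}$, and the members of $\cN_l$ have at most $k_l$ elements. Let $\rho=k\nu$ and $\rho_l=\rho+k_l-k$. Choose nested sets of new variables
\[
Y_1\supset\cdots\supset Y_m\supset Y_{m+1}=\{w_0\}\cup W_1\cup\cdots\cup W_\nu,\qquad |Y_l|=2\rho_l+1.
\]
Take further variables $v_1,\ldots,v_m$ and put $Z_l=\{v_1,\ldots,v_{l-1}\}$.

Let $\cH$ consist of the members of $L$ other than the edges $e_c$ with $c\notin\Phi_0$, together with the sets $e_c\cup\{x_i^0\}$ and $e_c\cup\{x_i^1\}$ for $c\in\Phi_i$, $i\geq1$. Every member of $C$ contains a member of $\cH$, and no member of $E$ does.

In the polynomial ring on $X\cup Y_1\cup Z_{m+1}$, let $I$ be generated by
\[
\begin{array}{ll}
N_l\cup Z_l\cup\{w\} & \text{for } l\leq m,\ w\in Y_l,\\
\{x\}\cup Z_{m+1}\cup\{w\} & \text{for } j\leq\nu,\ w\in W_j,\ x\in X\setminus U_j,\\
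H\cup Z_{m+1}\cup\{w_0\} & \text{for } H\in\cH.
\end{array}
\]
This list can be written down in polynomial time. Put $r=\rho+|X|-k$. We show that $\spdim P_I\leq r$ if and only if the cube system has a solution.

For $F\in\cN_l$, the slice of $P_I$ at $F$ consists of the sets which contain $Z_l$ and meet a certain set $Y(F)$. If $l\leq m$, then $Y(F)=Y_l$. If $F\in\Delta$, then $Y(F)$ is the union of the $W_j$ with $F\not\subset U_j$, together with $w_0$ if $F$ contains a member of $\cH$. Thus $Y(F)=Y_{m+1}$ for $F\in C$, while $|Y(F)|\leq2(\rho-k)+1$ for $F\in\Delta\setminus C$. By Lemma~\ref{basic}(a), the slice has a partition whose tops omit at most $\lfloor|Y(F)|/2\rfloor$ elements.

Suppose there is a solution. We multiply the partitions of $\cN_1,\ldots,\cN_m$ and $C$, given by Lemma~\ref{layers} and Proposition~\ref{encode}(a), by the partitions of their slices. The resulting tops omit at most $|X|-k_l+\rho_l=r$ elements. For $F\in\Delta\setminus C$ we multiply the singleton $F$ by the partition of its slice. These tops omit at most $|X|+\rho-k=r$ elements. Hence $\spdim P_I\leq r$.

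Conversely, fix a partition of $P_I$ whose tops omit at most $r$ elements. Let $F\in\cN_l$, with $F\in C$ in case $l=m+1$, and let $w\in Y_l$. Denote by $B(F,w)$ the top of the interval containing $F\cup Z_l\cup\{w\}$. We prove by induction on $l$ that
\begin{equation}\label{tight}
B(F,w)\cap X\in\cN_l,\qquad |B(F,w)\cap X|=k_l,\qquad Z_{m+1}\subset B(F,w).
\end{equation}

The set $F'=B(F,w)\cap X$ contains $F$, so it lies in $\cN_j$ for some $j\leq l$. Assume that $j<l$. The interval containing $F\cup Z_l\cup\{w\}$ also contains $F'\cup Z_l\cup\{w\}$. By induction $Z_{m+1}\subset B(F',w)$, so the interval containing $F'\cup Z_j\cup\{w\}$ contains $F'\cup Z_l\cup\{w\}$ as well. The two intervals therefore coincide, and they contain $F\cup Z_j\cup\{w\}$. But this set is not in $P_I$, because $Z_j$ does not contain $Z_l$. Hence $j=l$.

It follows that for every $w\in Y_l$ the set $B(F,w)$ omits at least $|X|-k_l$ elements of $X$, and so at most $\rho_l$ other elements. We apply Lemma~\ref{basic}(b) to $F\cup Z_l\notin P_I$ and $Y_l$. It shows that each $B(F,w)$ omits exactly $\rho_l$ elements of $Y_l$. Therefore it omits exactly $|X|-k_l$ elements of $X$, and no $v_j$. This proves (\ref{tight}).

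Finally consider the induced partition of the slice of $P_I$ at $Z_{m+1}\cup\{w_0\}$. This slice contains $C$ and is disjoint from $E$. By (\ref{tight}), the intervals which meet $C$ have as tops faces of $\Delta$ with $k$ elements. Proposition~\ref{encode}(b) yields a solution.
\end{proof}

\begin{Corollary}\label{lower}
There is an $\varepsilon>0$ such that neither problem (a) nor problem (b) of Theorem~\ref{main} can be solved, even nondeterministically, in time $O(2^{N^\varepsilon})$ on inputs of length $N$. In particular, neither is in $\mathrm{P}$ or in $\mathrm{NP}$. They can be solved in deterministic time $2^{N^{O(1)}}$ if and only if $\mathrm{EXP}=\NEXP$.
\end{Corollary}

\begin{proof}
By the nondeterministic time hierarchy theorem \cite[Chapter 3]{AB}, some language in $\NEXP$ is not accepted in nondeterministic time $O(2^N)$. It reduces to our problems in time $O(N^c)$ for some $c$, and we may take $\varepsilon=1/(2c)$. The last statement follows from completeness.
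\end{proof}

\section{Comparisons and counterexamples}

In this section we compare the Stanley depth with the depth, and $\sdepth I$ with $\sdepth S/I$. Katth\"an \cite{Ka} suggested amplifying the example of \cite{DGKM} by a tensor product, and observed that the Stanley depth is only superadditive. With many factors, an averaging argument overcomes this obstacle.

\begin{Proposition}\label{average}
Let $\Delta$ be a simplicial complex with $f$ faces, each having at most $k$ elements, and suppose that $\sdepth\Delta<k$. Then the join of $s$ copies of $\Delta$ has Stanley depth at most $s(k-1/f)$.
\end{Proposition}

\begin{proof}
Fix a partition of the join, and choose a face $F_1\cup\cdots\cup F_s$ uniformly at random. Let $B_1\cup\cdots\cup B_s$ be the top of its interval. If all $F_j$ with $j\neq i$ are fixed, then $B_i$ is the top of the interval containing $F_i$ in the induced partition of a slice. This slice is $\Delta$, so $|B_i|\leq k-1$ for at least one of the $f$ choices of $F_i$. Since always $|B_i|\leq k$, the expected value of $|B_i|$ is at most $k-1/f$. Summing over $i$, we find a top with at most $s(k-1/f)$ elements.
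\end{proof}

\begin{Corollary}\label{ringgap}
For every field and every $s\geq1$ there is a squarefree monomial ideal $I$ in $16s$ variables such that $S/I$ is Cohen--Macaulay of dimension $4s$ and
\[
\sdepth S/I\leq\depth S/I-s/228.
\]
\end{Corollary}

\begin{proof}
By \cite[Theorem 3.5 and Remark 3.7]{DGKM} there is a constructible, non-partitionable complex with $f$-vector $(1,16,71,98,42)$. It has $228$ faces, it is Cohen--Macaulay over every field, and its Stanley depth is less than $4$. The Stanley--Reisner ring of its $s$-fold join is a tensor product of $s$ Cohen--Macaulay rings of dimension $4$. Now apply Proposition~\ref{average}.
\end{proof}

We now pass from quotients to ideals. The proof uses the pigeonhole principle in the manner of \cite[Theorem 3.1]{DGKM}, where many copies of a complex are glued along an induced subcomplex. Our gluing needs no such hypothesis, and it takes place at the top of the poset.

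\begin{Theorem}\label{transfer}
Let $0\neq J\subsetneq I\subset S$ be squarefree monomial ideals, where $I=S$ is allowed. Then there are a squarefree monomial ideal $I'$ in a polynomial ring $S'$ and an integer $e$ such that
\begin{enumerate}
\item[(a)] $\sdepth I'\leq\sdepth I/J+e$;
\item[(b)] $\depth I'\geq\depth I/J+e$;
\item[(c)] $\sdepth S'/I'\geq\min\{\sdepth S/J-1,\ \sdepth S/I\}+e$, provided $I\neq S$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $X$ be the set of the $n$ variables of $S$, and put $R=P_{I/J}$. The construction has two steps.

For a finite set $Y$ let $Q(Y)$ be the family of subsets which omit at most one element. If $P$ is a nonempty family and $|Y|>|P|$, then
\begin{equation}\label{boost}
\spdim P*Q(Y)\geq\spdim P+1.
\end{equation}
Indeed, in a partition of $P*Q(Y)$ at most $|P|$ tops contain $Y$, and each of the corresponding bottoms omits at most one element of $Y$. So some $y\in Y$ lies in all these bottoms. Then every interval contributing to the slice at $Y\setminus\{y\}$ has a top which omits $y$. This slice is $P$, and (\ref{boost}) follows.

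Applying (\ref{boost}) $n$ times, we obtain a family $Q=Q(Y_1)*\cdots*Q(Y_n)$ on $Y=Y_1\cup\cdots\cup Y_n$ with
\begin{equation}\label{boosted}
\spdim R*Q\geq\spdim R+n.
\end{equation}
The members of $Q$ omit at most $n$ elements, and $Q=P_{\mathfrak q}$ for an ideal $\mathfrak q\subset K[Y]$.

For the second step, let $N_1,\ldots,N_m$ be the minimal generators of $J$, and fix an integer $h>2^{n+|Y|}$. For $x\in X$ put $A_x=\{j: x\in N_j\}$, and let
\[
\tilde X=\{(x,\eta): x\in X,\ \eta\in[h]^{A_x}\}.
\]
For $\omega\in[h]^m$ and $F\subset X$ we define
\[
F_\omega=\tilde X\setminus\{(x,\omega|_{A_x}): x\in X\setminus F\}.
\]
For fixed $\omega$, the map $F\mapsto F_\omega$ is an isomorphism of $2^X$ onto the interval $[\emptyset_\omega,\tilde X]$, and it preserves the number of omitted elements. The set $F_\omega$ determines $F$. If $F\notin P_J$, then $X\setminus F$ meets every $N_j$, so $F_\omega$ also determines $\omega$. If $F\supset N_j$, then $F_\omega$ does not depend on $\omega_j$.

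For a family $P$ on $X$ write $P_\omega=\{F_\omega: F\in P\}$. The families $\bigcup_\omega(P_J)_\omega$ and $\bigcup_\omega(P_I)_\omega$ are closed upwards, so they define ideals $\tilde J\subset\tilde I$ of $K[\tilde X]$. By the preceding remarks, $|P_{\tilde J}|\leq2^nh^{m-1}$, and $P_{\tilde I/\tilde J}$ is the disjoint union of the $h^m$ families $R_\omega$. Moreover, members of different $R_\omega$ are incomparable, since a superset of $F_\omega$ is again of the form $F'_\omega$.

Let $S'=K[\tilde X\cup Y]$, let $n'=|\tilde X|+|Y|$, and put
\[
I'=\tilde JS'+\tilde I\mathfrak qS',\qquad e=n'-2n.
\]
Then $P_{I'}$ is the disjoint union of $T=P_{\tilde J}*2^Y$ and the $h^m$ \emph{copies} $R_\omega*Q$. The family $T$ is closed upwards, and $|T|<h^m$.

(a) Fix a partition of $P_{I'}$. An interval which meets a copy has its bottom outside $T$, and hence in that same copy. So it meets no other copy, and it is contained in this copy unless its top lies in $T$. Fewer than $h^m$ intervals have their top in $T$. Therefore some copy is a union of intervals of the partition. By (\ref{boosted}), one of their tops omits at least $\spdim R+n=2n-\sdepth I/J$ elements. This proves (a).

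(b) A squarefree monomial ideal generated in degrees at least $d$ has depth at least $d$, see \cite[Proposition 3.1(c)]{HVZ}. Hence $\depth\mathfrak q\geq|Y|-n$ and $\depth\tilde J\geq|\tilde X|-n$. In particular,
\[
\depth\tilde JS'\geq n'-n\geq\depth I/J+e.
\]
Up to shifts and renaming of variables, $\tilde I/\tilde J$ is a direct sum of $h^m$ modules, each obtained from $I/J$ by adjoining $|\tilde X|-n$ variables. Since $I'/\tilde JS'\cong(\tilde I/\tilde J)\otimes_K\mathfrak q$, we get
\[
\depth I'/\tilde JS'\geq(\depth I/J+|\tilde X|-n)+(|Y|-n)=\depth I/J+e.
\]
The depth lemma now gives (b).

(c) Let $O$ be the family of subsets of $\tilde X$ which are not of the form $F_\omega$. Then $P_{S'/I'}$ is the disjoint union of $O*2^Y$ and the families
\[
(P_{S/J})_\omega*(2^Y\setminus Q),\qquad (P_{S/I})_\omega*Q\qquad(\omega\in[h]^m).
\]
By Lemma~\ref{basic}(c), both $\spdim O$ and $\spdim(2^Y\setminus Q)$ are at most $n+1$. Also $\spdim Q\leq n$. Hence
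\[
\spdim P_{S'/I'}\leq\max\{\spdim P_{S/J}+n+1,\ \spdim P_{S/I}+n\},
\]
which is (c).
\end{proof}

\begin{Corollary}\label{idealgap}
For every field and every integer $c\geq1$ there are squarefree monomial ideals $I_1\subset S_1$ and $I_2\subset S_2$ with
\[
\sdepth I_1\leq\depth I_1-c\qquad\text{and}\qquad\sdepth I_2\leq\sdepth S_2/I_2-c.
\]
\end{Corollary}

\begin{proof}
For $I_1$, apply parts (a) and (b) of Theorem~\ref{transfer} to the ring of Corollary~\ref{ringgap} with $s=228c$.

For $I_2$, put $d=2c+2$. Let $S=K[A\cup B]$, where $A$ and $B$ are disjoint sets of $d$ and $2d$ variables, and let $I=(A)$ and $J=(A)(B)$. Then $P_{I/J}$ is the family of nonempty subsets of $A$, so $\sdepth I/J=c+1$ by Lemma~\ref{basic}(a). Clearly $\sdepth S/I=2d$. The family $P_{S/J}$ consists of $[\emptyset,A]$ and the nonempty subsets of $B$, so $\sdepth S/J\geq d$ by the same lemma. Parts (a) and (c) of Theorem~\ref{transfer} give $\sdepth I'\leq c+1+e$ and $\sdepth S'/I'\geq2c+1+e$.
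\end{proof}

Katth\"an \cite{Ka} also conjectured that the Betti poset of $I$ determines $n-\sdepth I$ and $n-\sdepth S/I$. He showed that this would imply the first two inequalities in the introduction, so that conjecture is false as well.

Our results leave two natural problems unanswered. The first concerns the invariant $\fdepth$, which is defined by prime filtrations and shown to be computable in \cite{HVZ}. The second arises because the ratio of Stanley depth to depth obtained in Corollary~\ref{ringgap} is only known to be at most $911/912$.

\begin{Question}
Is it $\NEXP$-complete to decide whether $\fdepth I/J\geq k$? Is there a constant $\delta>0$ such that $\sdepth S/I\geq\delta\cdot\depth S/I$ for all monomial ideals $I$?
\end{Question}

\end{document}
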